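\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{statement}[theorem]{Statement}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}
\def\Rset{{\mathbb R}}
\def\Zset{{\mathbb Z}}
\def\Cset{{\mathbb C}}
\def\Ascr{{\cal A}}
\def\Pscr{{\cal P}}
\def\Rscr{{\cal R}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{\large\bf A Hive Model of Quadratic Size for Products of Unitary Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Three vectors are the spectra of $n\times n$ Hermitian matrices with zero sum if and only if they form the border of a concave cocirculation (a hive) in the triangular grid of size $n$. Thus the exponentially many inequalities of Horn can be replaced by a linear system of size $O(n^2)$.

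We construct such a system for the multiplicative problem. Three conjugacy classes of $SU(n)$ contain matrices with product $I$ if and only if their logarithmic spectra form the border of a concave cocirculation that carries a {\em triflow} of prescribed value. A triflow consists of three flows in the grid with a common divergence at the inner vertices, and its capacities are the slacks of the rhombus inequalities.

Hence the Agnihotri--Woodward--Belkale polytope for $q$ factors is the projection of a polyhedron defined by $O(qn^2)$ explicit constraints with bounded integer coefficients. This gives a formula for the least level at which an $sl_n$ fusion coefficient is nonzero, and strongly polynomial algorithms for membership in the polytope and for linear optimization over it.
\end{abstract}

\noindent{\sl Keywords\/}: Cocirculation, Hive, Multiplicative Horn problem, Two-step puzzle, Flow, Extended formulation

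\section{Introduction} \label{sec:intr}

Let $G$ be the directed graph obtained by cutting an equilateral triangle of side $n\ge2$ into unit triangles, so that each of them is bounded by a directed circuit. A {\em concave cocirculation} records the increments, along the edges of $G$, of a concave function that is affine on each unit triangle. Its restriction to the three sides is its {\em border}. For a triple $\sigma=(\sigma^1,\sigma^2,\sigma^3)$ of nonincreasing $n$-tuples with total sum zero, the following properties are equivalent~\cite{KT,KTW}:
\begin{itemize}
\item[(P1)] $\sigma^1,\sigma^2,\sigma^3$ are the spectra of Hermitian matrices with zero sum;
\item[(P2)] $\sigma$ satisfies Horn's inequalities, which are indexed by puzzles;
\item[(P3)] $\sigma$ is the border of a concave cocirculation in $G$.
\end{itemize}
Karzanov~\cite{Ka} proved the equivalence of (P2) and (P3) directly, by linear programming duality and uncrossing. These two descriptions differ greatly in size. Exponentially many of the inequalities in (P2) are irredundant, while (P3) is a system of $O(n^2)$ local constraints. Because of (P3), property (P1) and the positivity of a Littlewood--Richardson coefficient can be tested in strongly polynomial time~\cite{DM,MS}.

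We study the multiplicative version of (P1). Write $\ex(x):=\exp(2\pi\sqrt{-1}\,x)$. The conjugacy classes of $SU(n)$ correspond to the points of the simplex
$$
\Ascr_n:=\{\alpha\in\Rset^n:\ \alpha_1\ge\dots\ge\alpha_n\ge\alpha_1-1,\ \ \alpha_1+\dots+\alpha_n=0\},
$$
the class of $\alpha$ having the eigenvalues $\ex(\alpha_j)$. The problem is:
\begin{equation}\label{eq:problem}
\parbox{0.84\textwidth}{given $\sigma\in\Ascr_n^3$, decide whether there are matrices $A_i$ in the classes $\sigma^i$ such that $A_1A_2A_3=I$.}
\end{equation}
Let $\Pscr_n$ be the set of $\sigma$ for which the answer is positive.

The counterpart of (P2) is known. Agnihotri and Woodward~\cite{AW} and Belkale~\cite{Be1} showed that $\Pscr_n$ is a polytope whose inequalities are indexed by the nonzero Gromov--Witten invariants of Grassmannians. By the work of Buch, Kresch, Purbhoo and Tamvakis~\cite{BKT,BKPT}, these invariants count {\em two-step puzzles}.

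The earlier results closest to a counterpart of (P3) are as follows. For $n\le4$ one can attach an explicit threshold level to each hive, and this describes the fusion rules of $sl_n$; see B\'egin, Kirillov, Mathieu and Walton~\cite{BKMW} and Rasmussen and Walton~\cite{RW}. One can also intersect the $n^2$ copies of Horn's cone obtained from the action of the centre of $SU(n)$. Orevkov and Orevkov~\cite{OO} found by computer that this gives $\Pscr_n$ for $n\le14$, but not for $n=15$. For arbitrary $n$, Fran\c{c}ois and Tarrago~\cite{FT} expressed the density of a product of two regular conjugacy classes as a sum of volumes of hive-like polytopes. Their polytopes are indexed by the tilings of a hexagon, so the resulting criterion is a disjunction of many linear systems.

Our aim is to give, for every $n$, a single linear system of size $O(n^2)$ that describes $\Pscr_n$. We know of no earlier description of polynomial size. The system retains the ordinary concave cocirculation with border $\sigma$ and adds one requirement: its rhombus slacks, regarded as edge capacities, must support three coupled flows of sufficiently large value.

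The proof uses two-step puzzles twice. A puzzle of size $n$ yields a solution of the program dual to the flow problem, and this shows that our system implies all the inequalities of $\Pscr_n$. In the other direction, level-rank duality turns a point of $\Pscr_n$ into a sequence of puzzles of growing size. Scaled down to $G$, they converge to the required cocirculation.

Section~\ref{sec:prelim} fixes coordinates and gives two facts about cocirculations. Section~\ref{sec:theorem} defines triflows and states the main result (Theorem~\ref{tm:main}) with its corollaries. The dual of the flow problem is described in Section~\ref{sec:lp}. Section~\ref{sec:puzzle} recalls the results from quantum Schubert calculus that we use and attaches three maps to a puzzle. The theorem is proved in Section~\ref{sec:proof}, and Section~\ref{sec:concl} discusses its scope.

\section{Preliminaries} \label{sec:prelim}

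The index $i$ ranges over $1,2,3$ and is read modulo 3. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the unit vectors of $\Rset^3$, let $H$ be the plane $x_1+x_2+x_3=0$, and put
$$
\xi_i:=\epsilon_{i-1}-\epsilon_{i+1},\qquad \zeta:=\ex(1/6),\qquad \omega:=\zeta^2 .
$$
We identify $H$ with $\Cset$ so that $\xi_1=1$, $\xi_2=\omega$, $\xi_3=\omega^2$. Then
\begin{equation}\label{eq:rot}
\zeta\xi_i=-\xi_{i-1}=\epsilon_i-\epsilon_{i+1},\qquad
\bar\zeta\xi_i=-\xi_{i+1}=\epsilon_{i-1}-\epsilon_i .
\end{equation}
For $a,b\in\Cset$, define $t(a):=\frac2{\sqrt3}\,{\rm Im}\,a$ and $[a,b]:=t(\bar ab)$. The form $[\cdot,\cdot]$ is skew-symmetric and invariant under rotations. The coordinates of $x\in H$ are given by
\begin{equation}\label{eq:coord}
x_i=[\xi_i,x];\qquad\mbox{in particular,}\quad (a\xi_i)_i=t(a).
\end{equation}

The vertices of the {\em grid} $G$ of size $n$ are the integer points of the triangle $\Rscr:=\{x\in\Rset^3_+: x_1+x_2+x_3=n\}$. Its edges of {\em type} $i$ are the pairs of vertices $(v,v+\xi_i)$, and $i(e)$ denotes the type of an edge $e$. The {\em side} $B_i$ lies on the line $x_i=0$, opposite to the {\em corner} $c_i:=n\epsilon_i$. It is a directed path with vertices $b_i^0,\dots,b_i^n$, where $b_i^j$ has $x_{i-1}=j$. The vertices $b_i^j$ with $0<j<n$ are called {\em side vertices}. Edges on the sides are {\em outer}; vertices and edges not on the sides are {\em inner}.

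As in~\cite{Ka}, a unit triangle is {\em normal} if its boundary is directed counterclockwise, and {\em turned-over} otherwise. The directed boundary passes through the types in the order $i,i+1,i+2$ in the first case, and $i,i+2,i+1$ in the second. So in both cases the counterclockwise order of types is $1,2,3$. Every edge has a normal triangle on its left, and every inner edge has a turned-over triangle on its right.

A {\em cocirculation} is a function $h:E(G)\to\Rset$ that sums to zero around each unit triangle $T$. Its values on the edges of $T$ of types $1,2,3$ form a vector $h_T\in H$. Its border $\sigma$ is given by $\sigma^i_j:=h(b_i^{j-1},b_i^j)$. If an inner edge $e$ lies in the normal triangle $\Delta$ and the turned-over triangle $\nabla$, then $h_\Delta$ and $h_\nabla$ agree in coordinate $i(e)$. Hence
\begin{equation}\label{eq:bend}
h_\Delta-h_\nabla=m(e)\,\xi_{i(e)}
\end{equation}
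for a real number $m(e)$, which we call the {\em bend} of $h$ at $e$. It is the slack of the concavity inequality for the rhombus $\Delta\cup\nabla$. Thus $h$ is {\em concave} if and only if $m\ge0$.

For a triple $\sigma$, define the {\em gap} at a side vertex and the {\em width} by
$$
\gamma(b_i^j):=\sigma^i_j-\sigma^i_{j+1},\qquad
W(\sigma):=\sum_i(\sigma^i_1-\sigma^i_n).
$$
The width is the sum of all gaps. The following description of bends is standard; cf.~\cite{KT,BCDLT}.

\begin{statement}\label{st:bends}
Let a function $m$ on the inner edges satisfy
\begin{equation}\label{eq:balance}
\sum_{e\ {\rm enters}\ v}m(e)\,\xi_{i(e)}=\sum_{e\ {\rm leaves}\ v}m(e)\,\xi_{i(e)}
\qquad\mbox{for each inner vertex }v.
\end{equation}
Then $m$ is the function of bends of a cocirculation. The gap of its border at a side vertex $v$ is the sum of $m$ over the two inner edges incident with $v$.
\end{statement}
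\begin{proof}
By~\eqref{eq:balance}, the differences prescribed by~\eqref{eq:bend} add up to zero around each inner vertex. So there are vectors $h_T\in H$ satisfying~\eqref{eq:bend}. Two adjacent triangles assign the same value to their common edge, and we obtain a cocirculation.

A side vertex $v$ of $B_i$ lies in three triangles $\Delta,\nabla,\Delta'$, in this order along $B_i$. They are separated by an edge $e$ of type $i+1$ leaving $v$ and an edge $e'$ of type $i-1$ entering $v$. The gap is the $i$th coordinate of $h_\Delta-h_{\Delta'}=m(e)\xi_{i+1}-m(e')\xi_{i-1}$, which is $m(e)+m(e')$.
\end{proof}

For a map $z$ on the vertices and an edge $e=(v,v')$, write $\partial_ez:=z(v')-z(v)$. A map $z:V(G)\to\Rset^3$ is {\em anchored}, of {\em size} $S$, if $z_1+z_2+z_3=S$ everywhere and $z_i=0$ on $B_i$ for each $i$. For such a map, put
$$
\sigma[z]:=\sum_i\sum_{j=1}^n\sigma^i_j\,\bigl(z_{i-1}(b_i^j)-z_{i-1}(b_i^{j-1})\bigr).
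$$

\begin{statement}\label{st:green}
If $h$ is a cocirculation with border $\sigma$ and bends $m$, and $z$ is anchored, then
$\sigma[z]=\sum_{e\ {\rm inner}}m(e)\,\partial_ez_{i(e)}$.
\end{statement}
\begin{proof}
For each unit triangle $T$ we have $\sum_{e\subset T}[\partial_ez,h_T]=0$. Add these equalities over the normal triangles and subtract them over the turned-over ones. An inner edge of type $i$ contributes $[\partial_ez,m(e)\xi_i]=-m(e)\,\partial_ez_i$. An edge of $B_i$ has $\partial_ez=(\partial_ez_{i-1})\,\xi_i$ and contributes $h(e)\,\partial_ez_{i-1}$.
\end{proof}

\section{Theorem} \label{sec:theorem}

A {\em flow} is any function $f:E(G)\to\Rset$; a negative value means movement against the direction of the edge. Its divergence $\diver f(v)$ is the sum of $f$ over the edges leaving $v$ minus the sum over the edges entering $v$.

Let $h$ be a concave cocirculation with bends $m$ and gaps $\gamma$.

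\medskip\noindent
{\bf Definition.} A {\em triflow} carried by $h$ is a triple of flows $g=(g_1,g_2,g_3)$ such that:
\begin{itemize}
\item[(F1)] on each edge $e$ of type $i$ one has $g_{i-1}(e)\le0\le g_{i+1}(e)$; moreover, $|g_i(e)|\le m(e)$ if $e$ is inner, and $g_i(e)=0$ if $e$ is outer;
\item[(F2)] at each inner vertex $v$ the three flows have the same divergence, denoted by $y(v)$;
\item[(F3)] $|\diver g_{i-1}(v)-\diver g_{i+1}(v)|\le\gamma(v)$ at each side vertex $v$ of $B_i$.
\end{itemize}
The {\em value} of $g$ is
\begin{equation}\label{eq:value}
\val(g):=\sum_{v\ {\rm inner}}y(v)+\sum_i\sum_{v\in B_i}\diver g_i(v)-\sum_i\diver g_i(c_i),
\end{equation}
where $v\in B_i$ includes both ends of $B_i$.

\medskip
In words, draw the triangle with $B_i$ at the bottom and $c_i$ at the top. The $i$th flow never rises, descends freely, and moves horizontally within the capacities $m$. The value is the net amount emitted by the inner vertices, counted once for all three flows, less a unit charge for each unit of the $i$th flow that leaves the top or reaches the bottom.

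\begin{theorem}\label{tm:main}
Let $\sigma\in\Ascr_n^3$. The conjugacy classes $\sigma^1,\sigma^2,\sigma^3$ of $SU(n)$ contain matrices with product $I$ if and only if some concave cocirculation in $G$ with border $\sigma$ carries a triflow $g$ with
\begin{equation}\label{eq:main}
\val(g)\ge W(\sigma)-2 .
\end{equation}
\end{theorem}

These conditions are jointly linear in $\sigma$, $h$ and $g$. All of them except~\eqref{eq:main} are homogeneous and local in the grid.

To illustrate the theorem, let $n=2$ and $\sigma^i=(a_i,-a_i)$. The cocirculation exists when $a_1,a_2,a_3$ obey the triangle inequalities. There are no inner vertices, so the largest value of a triflow is $0$, and~\eqref{eq:main} becomes $a_1+a_2+a_3\le1$. These are the conditions for a spherical triangle with sides $2\pi a_i$.

For $n=3$ there is one inner vertex $v$. Let $m_i$ be the sum of the bends on the two edges of type $i$ at $v$. Whatever part of $g_i$ leaves $v$ along other edges reaches $B_i$, so $\val(g)\le m_i$. The value $\min_im_i$ is attained by sending each $g_i$ along its two edges; here (F3) holds by Statement~\ref{st:bends}. Thus~\eqref{eq:main} becomes $\min_im_i\ge W(\sigma)-2$.

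\begin{corollary}\label{cor:size}
For $q\ge3$, the set of $(\sigma^1,\dots,\sigma^q)\in\Ascr_n^q$ whose classes contain matrices with product $I$ is the projection of a polyhedron defined by $O(qn^2)$ linear constraints in $O(qn^2)$ variables. The coefficients are integers bounded by an absolute constant. Membership in this set and linear optimization over it, with some of the $\sigma^j$ fixed if desired, are solvable in strongly polynomial time.
\end{corollary}
\begin{proof}
The class inverse to $\alpha$ is $\alpha^*:=(-\alpha_n,\dots,-\alpha_1)$. Put $\tau^1:=\sigma^1$ and $\tau^{q-1}:=(\sigma^q)^*$. The required matrices exist if and only if there are $\tau^2,\dots,\tau^{q-2}\in\Ascr_n$ such that $(\tau^{j-1},\sigma^j,(\tau^j)^*)\in\Pscr_n$ for $j=2,\dots,q-1$. Indeed, in one direction take for $\tau^j$ the class of $A_1\cdots A_j$. In the other, conjugate the successive triples of matrices so that they match.

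Now apply Theorem~\ref{tm:main} to each of the $q-2$ triples. The matrix of the resulting system depends only on $n$ and $q$. Tardos' algorithm~\cite{Ta} solves a linear program in polynomial time, using a number of arithmetic operations polynomial in the size of its matrix alone.
\end{proof}

Next, let $\lambda^1,\lambda^2,\lambda^3$ be partitions with fewer than $n$ parts whose total size is divisible by $n$, and put $\sigma^i_j:=\lambda^i_j-|\lambda^i|/n$. For a positive integer $k\ge\max_i\lambda^i_1$, let $N_k$ be the corresponding fusion coefficient, that is, the dimension of the space of $sl_n$ conformal blocks of level $k$ on the projective line. The quantum saturation theorem~\cite{Be2} says that $N_k\ne0$ if and only if $\sigma/k\in\Pscr_n$. Rescaling Theorem~\ref{tm:main} by $k$ gives the following.

\begin{corollary}\label{cor:level}
$N_k\ne0$ if and only if $k\ge\frac12\bigl(W(\sigma)-\max\val(g)\bigr)$. The maximum is over all concave cocirculations with border $\sigma$ and all triflows carried by them, and it is $-\infty$ if there are none.
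\end{corollary}

\section{Linear Programming Duality} \label{sec:lp}

In the proof we work with the objects dual to triflows. An anchored map $z$ is {\em monotone} if
\begin{equation}\label{eq:monot}
\partial_ez_{i-1}\ge0\ge\partial_ez_{i+1}\qquad\mbox{for each $i$ and each edge $e$ of type $i$}.
\end{equation}
That is, a coordinate of $z$ never moves in the direction opposite to the same coordinate of the vertex. An example of size 2 is $z(v)=2v/n$. For a concave cocirculation $h$ and a monotone map $z$ of size 2, define
\begin{equation}\label{eq:cost}
\cost_h(z):=\sum_{e\ {\rm inner}}m(e)\,|\partial_ez_{i(e)}|
+\sum_i\sum_{0<j<n}\gamma(b_i^j)\,|z_{i-1}(b_i^j)-1| .
\end{equation}

\begin{statement}\label{st:dual}
The maximum value of a triflow carried by $h$ equals the minimum of $\cost_h(z)$ over the monotone maps $z$ of size $2$.
\end{statement}
\begin{proof}
Let $z$ range over the affine space of anchored maps of size 2. Let $g$ range over the triples satisfying (F1), and $\beta$ over the functions on the side vertices with $|\beta|\le\gamma$. Consider
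$$
\Lambda(z;g,\beta):=\sum_e g(e)\cdot\partial_ez+\sum_i\sum_{0<j<n}\beta(b_i^j)\,\bigl(z_{i-1}(b_i^j)-1\bigr).
$$
Its supremum over $g,\beta$ is $\cost_h(z)$ if $z$ is monotone, and $+\infty$ otherwise.

The first sum equals $-\sum_v z(v)\cdot\diver g(v)$. The point $z(v)$ may move along $H$ at an inner vertex and along $\xi_i$ at a side vertex of $B_i$; it is fixed at a corner. So the infimum of $\Lambda$ over $z$ is finite exactly when (F2) holds and $\beta=\diver g_{i-1}-\diver g_{i+1}$ at the side vertices of $B_i$. Such a $\beta$ is admissible exactly when (F3) holds.

In this case $\Lambda$ does not depend on $z$. Evaluate it at the map $z^*$ equal to $(\frac23,\frac23,\frac23)$ at the inner vertices, to $\epsilon_{i-1}+\epsilon_{i+1}$ at the side vertices of $B_i$, and to $2\epsilon_i$ at $c_i$. Since each flow has total divergence zero, we get
$$
\Lambda=\sum_v\bigl((1,1,1)-z^*(v)\bigr)\cdot\diver g(v)=\val(g).
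$$
Both programs are feasible, so the statement follows from the duality theorem of linear programming.
\end{proof}

Call $\sigma\in\Ascr_n^3$ {\em feasible} if it is the border of a concave cocirculation $h$ such that
\begin{equation}\label{eq:feas}
\cost_h(z)\ge W(\sigma)-2\qquad\mbox{for each monotone map $z$ of size 2}.
\end{equation}
By Statement~\ref{st:dual}, Theorem~\ref{tm:main} asserts that $\Pscr_n$ is the set of feasible triples. The latter set is closed, being the projection of a polyhedron.

\section{Puzzle Model} \label{sec:puzzle}

Let $r,L\ge1$. We write $\lambda\subseteq r\times L$ for a partition $L\ge\lambda_1\ge\dots\ge\lambda_r\ge0$. It is encoded by the string $u(\lambda)$ of $r$ zeros and $L$ twos in which the $a$th zero from the right is preceded by exactly $\lambda_a$ twos. Suppose $\lambda^1,\lambda^2,\lambda^3\subseteq r\times L$ and an integer $d\ge0$ satisfy
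\begin{equation}\label{eq:dim}
|\lambda^1|+|\lambda^2|+|\lambda^3|=rL+d(r+L).
\end{equation}
Then $\langle\lambda^1,\lambda^2,\lambda^3\rangle_d$ denotes the corresponding Gromov--Witten invariant of degree $d$ of $\Gr(r,r+L)$. The isomorphism $\Gr(r,r+L)\cong\Gr(L,r+L)$ shows that it is unchanged when all three partitions are conjugated.

A {\em (two-step) puzzle} assigns to each edge $e$ of a grid a label $\ell(e)$ from the list $0,1,2,10,21,20,2(10),(21)0$. The outer edges must have labels $0,1,2$. The labels of each unit triangle, read counterclockwise from a suitable edge, must form one of the {\em pieces}
\begin{equation}\label{eq:pieces}
\begin{array}{ll}
(2,2,2) & \mbox{({\em blank})},\\[2pt]
(2,0,20),\quad (2,1,21),\quad (2,10,2(10)) & \mbox{({\em thin})},\\[2pt]
(0,0,0),\quad (1,1,1),\quad (1,0,10),\quad (21,0,(21)0)\quad & \mbox{({\em special})}.
\end{array}
\end{equation}
The string on $B_i$ is read in the direction of $B_i$. This is the mirror image of the convention in~\cite{BKPT}, where everything is read clockwise.

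We use the following three published results.
\begin{itemize}
\item[(A)] \cite{AW,Be1} A triple $\sigma\in\Ascr_n^3$ belongs to $\Pscr_n$ if and only if
\begin{equation}\label{eq:horn}
\sum_i\ \sum_{j:\,u(\lambda^i)_j=0}\sigma^i_j\ \ge\ -d
\end{equation}
whenever $r+L=n$, $\lambda^i\subseteq r\times L$ and $\langle\lambda^1,\lambda^2,\lambda^3\rangle_d\ne0$.

\item[(B)] \cite[Theorem~1.2]{Be2} Assume~\eqref{eq:dim}. Then $\langle\lambda^1,\lambda^2,\lambda^3\rangle_d\ne0$ if and only if there are $A_i\in U(r)$ with eigenvalues $\ex(\lambda^i_a/L)$, $a=1,\dots,r$, such that $A_1A_2A_3=\ex(d/L)\,I$.

\item[(C)] \cite{BKT,BKPT} Assume~\eqref{eq:dim}. If $d>\min(r,L)$, the invariant is zero (see also~\cite{Yo}). Otherwise it equals the number of puzzles of size $r+L$ whose string on $B_i$ is obtained from $u(\lambda^i)$ by changing the first $d$ twos and the last $d$ zeros into ones.
\end{itemize}
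Here (A) is the usual statement~\cite[Theorem~1.1]{Be2} applied to the inverse classes; complex conjugation of matrices shows that passing to the inverse classes preserves $\Pscr_n$. Statement (B) is given in~\cite{Be2} for matrices of determinant 1 with product $\ex(-d/r)I$. Multiplying the $i$th matrix by $\ex(|\lambda^i|/(rL))$ gives our form.

As in~\cite{KTW,KZ}, we attach vectors to the labels so that a conservation law holds in each piece. Define $D(\ell)=(D_0(\ell),D_1(\ell),D_2(\ell))\in\Cset^3$ by the table
\begin{equation}\label{eq:table}
\begin{array}{c|cccccccc}
\ell & 0&1&2&10&21&20&2(10)&(21)0\\ \hline
D_0 & 1&0&0&\zeta&0&\zeta&\zeta^2&\zeta\\
D_1 & 0&1&0&\bar\zeta&\zeta&0&1&1\\
D_2 & 0&0&1&0&\bar\zeta&\bar\zeta&\bar\zeta&\bar\zeta^2\\ \hline
t(D_0)&0&0&0&1&0&1&1&1\\
t(D_1)&0&0&0&-1&1&0&0&0\\
t(D_2)&0&0&0&0&-1&-1&-1&-1
\end{array}
\end{equation}
The rule is $D(XY)=\bar\zeta D(X)+\zeta D(Y)$. Consequently every piece $(X,Y,Z)$ satisfies
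\begin{equation}\label{eq:conserv}
D(X)+\omega D(Y)+\omega^2D(Z)=0 .
\end{equation}

\begin{statement}\label{st:maps}
Consider a puzzle in which each side has $n_a$ letters $a$, for $a=0,1,2$. There are maps $z^0,z^1,z^2$ from the vertices of its grid to $\Rset^3$ with $\partial_ez^a=D_a(\ell(e))\,\xi_{i(e)}$ for all $e$, such that:
\begin{itemize}
\item[(i)] $z^a$ is anchored of size $n_a$, and $z^a_{i-1}(b_i^j)$ is the number of letters $a$ among the first $j$ letters of $B_i$;
\item[(ii)] $z^1$ is monotone;
\item[(iii)] all coordinates of $z^2$ are nonnegative.
\end{itemize}
Moreover, the puzzle has exactly $(n_0+n_1)^2$ special pieces.
\end{statement}
\begin{proof}
By~\eqref{eq:conserv}, the prescribed increments sum to zero around each unit triangle, so the maps exist. Normalize them by $z^a(c_2)=n_a\epsilon_2$. Along $B_i$ the map $z^a$ moves by $\xi_i$ at each letter $a$ and is constant otherwise. Following $B_1,B_2,B_3$ in turn from $c_2$, we obtain (i).

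Since $D_1\in\{0,1,\zeta,\bar\zeta\}$, property (ii) follows from~\eqref{eq:rot}.

On an edge of type $i$ we have $\partial_ez^2_i=t(D_2(\ell(e)))\le0$. From any vertex, a directed path of edges of type $i$ leads to the boundary, where $z^2_i\ge0$ by (i). This gives (iii).

Finally, extend $z^0+z^1$ affinely over each unit triangle and put $F:=D_0+D_1$. Since $[\xi_i,\xi_{i+1}]=1$, the Jacobian of this map on a piece $(X,Y,Z)$ is $[F(X),\omega F(Y)]$. It is 0 when $X=2$, that is, on the blank and thin pieces. It is $[1,\omega]=1$ on the first three special pieces, and $[\zeta,\omega]=1$ on the fourth. The sum of the Jacobians is the signed area enclosed by the image of the boundary, measured in unit triangles. By (i), this image runs once counterclockwise around a triangle of side $n_0+n_1$.
\end{proof}

\section{Proof of the Theorem} \label{sec:proof}

There are three lemmas. The first shows that feasible triples lie in $\Pscr_n$, and the other two give the converse.

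\begin{lemma}\label{lm:suff}
Every feasible $\sigma$ satisfies the inequalities~\eqref{eq:horn}.
\end{lemma}
\begin{proof}
Let $h$ be as in~\eqref{eq:feas}, and let $\langle\lambda^1,\lambda^2,\lambda^3\rangle_d\ne0$ with $r+L=n$. By (C) there is a puzzle on $G$ with $n_0=r-d$ and $n_1=2d$. Take its maps $z^a$ and put $z:=z^0+\frac12z^1$. This is an anchored map of size $r$.

Table~\eqref{eq:table} shows that $t(D_0)+\frac12t(D_1)\ge\frac12|t(D_1)|$ for every label. Since $m\ge0$, Statement~\ref{st:green} gives
\begin{equation}\label{eq:inner}
\sigma[z]\ \ge\ \frac12\sum_{e\ {\rm inner}}m(e)\,|\partial_ez^1_{i(e)}| .
\end{equation}

Fix a side $B_i$. Write $Z_a(j):=z^a_{i-1}(b_i^j)$, and let $N(j)$ be the number of zeros among the first $j$ letters of $u(\lambda^i)$. Then $N(j)-Z_0(j)$ counts the ones in the first $j$ places that came from zeros. Only $d$ ones came from twos, so $N(j)-Z_0(j)\ge\max(Z_1(j)-d,\,0)$. Equivalently,
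$$
N(j)-z_{i-1}(b_i^j)\ \ge\ \tfrac12\bigl(|Z_1(j)-d|-d\bigr).
$$
The left-hand side vanishes for $j=0$ and $j=n$. Let $Q$ be the left-hand side of~\eqref{eq:horn}. Summing by parts along each side, and using $\gamma\ge0$, we get
\begin{equation}\label{eq:outer}
Q-\sigma[z]\ \ge\ \frac12\sum_i\sum_{0<j<n}\gamma(b_i^j)\,|z^1_{i-1}(b_i^j)-d|\ -\ \frac d2\,W(\sigma).
\end{equation}

If $d=0$, then \eqref{eq:inner} and \eqref{eq:outer} give $Q\ge0$. If $d>0$, then $z^1/d$ is a monotone map of size 2, and they give
$$
Q\ \ge\ \frac d2\bigl(\cost_h(z^1/d)-W(\sigma)\bigr)\ \ge\ -d .
$$
\end{proof}

We turn to the converse. By (A), $\Pscr_n$ is a rational polytope, and the set of feasible triples is closed. So it suffices to treat a rational point $\sigma\in\Pscr_n$. Fix such a point and a positive integer $k$ for which $k\sigma$ is integral.

The next lemma exchanges the roles of $n$ and $k$. Its main step is the familiar level-rank duality, which we deduce from (B).

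\begin{lemma}\label{lm:rank}
There are an integer $\delta\ge0$ and partitions $\mu^1,\mu^2,\mu^3\subseteq k\times n$ such that:
\begin{itemize}
\item[(a)] for $0<j<n$, exactly $k\gamma(b_i^j)$ parts of $\mu^i$ are equal to $j$;
\item[(b)] if $\delta>0$, no part is equal to $n$;
\item[(c)] for each integer $M>\delta$, the invariant $\langle M\mu^1,M\mu^2,M\mu^3+\delta\rangle_\delta$ of $\Gr(k,k+Mn)$ is nonzero. Here $\delta$ is added to each of the $k$ parts of $M\mu^3$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\lambda^i_j:=k(\sigma^i_j-\sigma^i_n)$ and $w:=-k(\sigma^1_n+\sigma^2_n+\sigma^3_n)$. Then $\lambda^i\subseteq n\times k$, $\lambda^i_n=0$ and $\sum_i|\lambda^i|=nw$. Multiplying a solution of~\eqref{eq:problem} by scalars, we obtain $A_i\in U(n)$ with eigenvalues $\ex(\lambda^i_j/k)$ and product $\ex(w/k)I$. Inequality~\eqref{eq:horn} with $r=1$, $d=0$ and the partitions $(0),(0),(n-1)$, applied to the inverse classes, reads $\sigma^1_n+\sigma^2_n+\sigma^3_1\le0$. This means $w\ge\lambda^3_1$.

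Extend $\nu:=\lambda^3$ to a nonincreasing sequence indexed by $\Zset$ through $\nu_{j+n}=\nu_j-k$. The numbers $\nu_{1-d}+d$, for $d=0,1,\dots$, increase strictly and start at $\nu_1\le w$. Take the largest $d$ for which this number is at most $w$. Then $\nu_{1-d}+d\le w\le\nu_{-d}+d$. Therefore
$$
\tilde\nu_j:=\nu_{j-d}+d+k-w\qquad(j=1,\dots,n)
$$
defines a partition $\tilde\nu\subseteq n\times k$. Its size is $|\nu|+dk+n(d+k-w)$, whence $|\lambda^1|+|\lambda^2|+|\tilde\nu|=nk+d(n+k)$. The matrix $\ex((d-w)/k)A_3$ has the eigenvalues $\ex(\tilde\nu_j/k)$, and $A_1A_2$ times this matrix is $\ex(d/k)I$. By (B), $\langle\lambda^1,\lambda^2,\tilde\nu\rangle_d\ne0$.

Let $\mu^i\subseteq k\times n$ be the partition conjugate to $\lambda^i$. It satisfies (a) and has no part equal to $n$. Conjugate the three partitions in the last invariant and apply (B) to $\Gr(k,k+n)$. We obtain $C_1,C_2,\tilde C\in U(k)$ with product $\ex(d/n)I$, where $C_1,C_2$ have the eigenvalues $\ex(\mu^1_a/n)$ and $\ex(\mu^2_a/n)$. For each $j$ modulo $n$, the eigenvalue $\ex(j/n)$ of $\tilde C$ has multiplicity $\nu_{j-d}-\nu_{j-d+1}$. Hence $C_3:=\ex(-d/n)\tilde C$ has the eigenvalues $\ex(\mu^3_a/n)$, and $C_1C_2C_3=I$.

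If $w\ge k$, put $\delta:=w-k$. If $w<k$, put $\delta:=0$, replace $k-w$ zero parts of $\mu^3$ by $n$, and reorder. This is possible because $\mu^3$ has $k-\lambda^3_1\ge k-w$ zero parts, and it does not change the numbers $\ex(\mu^3_a/n)$. In both cases (a) and (b) hold, and $\sum_i|\mu^i|=n(k+\delta)$.

Let $L:=Mn$. The partitions in (c) fit in $k\times L$ by (b), and their total size is $L(k+\delta)+\delta k=kL+\delta(k+L)$. Now (c) follows from (B), applied to $C_1$, $C_2$ and $\ex(\delta/L)C_3$.
\end{proof}

In the puzzles given by (c), almost all boundary letters are twos. Limits of two-step puzzles in such a regime are also used in~\cite{FT}. Here we take the limit after the exchange of $n$ and $k$. The thin pieces then form a bounded total length of segments in $\Rscr$, and these segments supply the bends.

\begin{lemma}\label{lm:limit}
The triple $\sigma$ is feasible.
\end{lemma}
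\begin{proof}
For each large $M$, use Lemma~\ref{lm:rank} and (C) to choose a puzzle on the grid $G'$ of size $k+Mn$. It has
$$
n_0=k-\delta,\qquad n_1=2\delta,\qquad n_2=Mn-\delta .
$$
Put $\eta:=n/n_2$ and $p:=\eta z^2$. By Statement~\ref{st:maps}, $p$ maps the vertices of $G'$ into the triangle $\Rscr$ of the original grid $G$. The images of adjacent vertices are at distance at most $\eta$, and $\eta\to0$ as $M\to\infty$. For an edge $f$ of $G'$, let $p(f)\in\Rscr$ be the midpoint of the images of its ends.

\medskip
{\em Step 1: the boundary.} Call an outer edge of $G'$ {\em marked} if its label is 0 or 1. On the $i$th side there are $k+\delta$ marked edges. For each of them, $p(f)$ lies on $B_i$, and its coordinate $x_{i-1}$ is $\eta$ times the number of twos preceding $f$.

Of these edges, $\delta$ came from the first twos of the string. They have label 1 and $p(f)=b_i^0$; put $v_f:=b_i^0$. The other $k$ came from the zeros, so they correspond to the parts $\mu^i_a$, and $\delta$ of them have label 1. For such an edge the number of preceding twos differs from $M\mu^i_a$ by at most $\delta$; put $v_f:=b_i^j$ with $j=\mu^i_a$. In all cases $p(f)=v_f+O(\eta)$. The list of pairs $(\ell(f),v_f)$ does not depend on $M$.

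\medskip
{\em Step 2: the thin pieces.} Let $T$ be a thin piece whose edge with label 2 has type $i$. Its edge $f$ of type $i+1$ has a label $X_T\in\{0,1,10\}$. Let $f'$ be its third edge. The edge with label 2 is mapped by $p$ to a segment from some point $x$ to $x+\eta\xi_i$. The edge $f$ is collapsed to a point, because $D_2(X_T)=0$. Hence $p(f')=x+\frac12\eta\xi_i$. From the order of types along the directed boundary of $T$,
\begin{equation}\label{eq:ends}
p(f)=x+\eta\xi_i\ \mbox{ if $T$ is normal},\qquad p(f)=x\ \mbox{ if $T$ is turned-over}.
\end{equation}

Let $J_T\subset\Rscr$ be the segment joining $p(f)$ and $p(f')$. For an edge $e$ of $G$ of type $i$, let $l_T(e)$ be the length of the part of $J_T$ lying in the union of the one or two unit triangles of $G$ that contain $e$. For edges of the other types, put $l_T(e):=0$.

Take any map $\varphi:V(G)\to H$ and extend it affinely over the unit triangles of $G$. The unions just mentioned tile $\Rscr$, and their common boundaries are not parallel to $\xi_i$. On the union belonging to $e$, the derivative of $\varphi$ in the direction $\xi_i$ is $\partial_e\varphi$. So~\eqref{eq:ends} gives
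\begin{equation}\label{eq:incr}
\pm\bigl(\varphi(p(f))-\varphi(p(f'))\bigr)=\sum_{e\in E(G)}l_T(e)\,\partial_e\varphi ,
\end{equation}
with the plus sign if $T$ is normal and the minus sign otherwise.

\medskip
{\em Step 3: a summation identity.} Let $\kappa\in\{1,-1\}$ and $F:=D_0+\kappa D_1$. We claim that
\begin{equation}\label{eq:key}
\sum_{T\ {\rm thin}}\ \sum_{e\in E(G)}l_T(e)\,[F(X_T)\xi_{i(e)},\,\partial_e\varphi]
=\sum_{f\ {\rm marked}}F(\ell(f))\,\varphi_{i(f)-1}(v_f)+O(\eta),
\end{equation}
where the implied constant does not depend on $M$.

For an edge $f$ of $G'$, put $a(f):=F(\ell(f))\xi_{i(f)}$. For a unit triangle $T$ of $G'$, put
$$
S(T):=\sum_{f\subset T}[a(f),\,\omega\varphi(p(f))].
$$
Add $S(T)$ over the normal triangles and subtract it over the turned-over ones. The inner edges cancel, and the outer edges with label 2 contribute nothing. By Step~1 and the relation $[\xi_i,\omega x]=[\xi_{i-1},x]=x_{i-1}$, the marked edges give the right-hand side of~\eqref{eq:key}.

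Now compute the same sum piece by piece. By~\eqref{eq:conserv}, the three vectors $a(f)$ of a piece add up to zero. A blank piece has $S(T)=0$. A special piece has $S(T)=O(\eta)$, since $\varphi$ is Lipschitz, and there are only $(k+\delta)^2$ special pieces by Statement~\ref{st:maps}. For a thin piece, in the notation of Step~2, we have $a(f)=-a(f')=F(X_T)\,\omega\xi_i$. Therefore
$$
S(T)=[F(X_T)\xi_i,\ \varphi(p(f))-\varphi(p(f'))].
$$
Together with~\eqref{eq:incr}, this proves~\eqref{eq:key}.

\medskip
{\em Step 4: the cocirculation.} Define $m_M(e):=\frac1k\sum_{T\ {\rm thin}}l_T(e)\ge0$ for $e\in E(G)$. Take $\kappa=1$. Then $F(0)=F(1)=1$ and $F(10)=\zeta+\bar\zeta=1$. So the left-hand side of~\eqref{eq:key} is $k\sum_em_M(e)\,\partial_e\varphi_{i(e)}$.

For the map $\varphi(v):=\zeta\,(v-c_1)$ we have $\partial_e\varphi_{i(e)}=t(\zeta)=1$ on every edge. Hence $\sum_em_M(e)$ is bounded. Pass to a subsequence along which $m_M$ converges to a function $m\ge0$. Then, for every $\varphi$,
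\begin{equation}\label{eq:limit}
k\sum_{e\in E(G)}m(e)\,[\xi_{i(e)},\partial_e\varphi]=\sum_{f\ {\rm marked}}\varphi_{i(f)-1}(v_f).
\end{equation}

Taking the maps $\varphi$ supported at one inner vertex, we obtain~\eqref{eq:balance}. Next let $\varphi$ be $\xi_i$ at a side vertex $v$ of $B_i$ and zero elsewhere. The two outer edges at $v$ contribute nothing to~\eqref{eq:limit}. The inner edge $e$ of type $i+1$ leaving $v$ contributes $km(e)$, and the inner edge $e'$ of type $i-1$ entering $v$ contributes $km(e')$. The right-hand side is $k\gamma(v)$, by Lemma~\ref{lm:rank}(a). Thus $m(e)+m(e')=\gamma(v)$.

By Statement~\ref{st:bends}, there is a concave cocirculation with bends $m$ on the inner edges whose border has the same gaps as $\sigma$. On $B_i$ this border differs from $\sigma^i$ by a constant $\theta_i$. Both the border and $\sigma$ have total sum zero, so $\theta_1+\theta_2+\theta_3=0$. Subtracting $\theta_i$ on all edges of type $i$, we get a cocirculation $h$ with the same bends and with border $\sigma$.

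\medskip
{\em Step 5: the cost.} Let $z$ be a monotone map of size 2. Apply~\eqref{eq:key} with $\kappa=-1$ and $\varphi:=z-(\frac23,\frac23,\frac23)$. Now $F(0)=1$, $F(1)=-1$ and $F(10)=\zeta-\bar\zeta$. For an edge $e$ of type $i$, relations~\eqref{eq:rot} and~\eqref{eq:coord} give
$$
[F(X)\xi_i,\partial_ez]=
\begin{cases}
\partial_ez_i, & X=0,\\
-\partial_ez_i, & X=1,\\
\partial_ez_{i+1}-\partial_ez_{i-1}, & X=10 .
\end{cases}
$$
The third expression is nonpositive by~\eqref{eq:monot}. So all three are at most $|\partial_ez_i|$, which vanishes when $e$ is outer. Passing to the limit, we obtain
\begin{equation}\label{eq:lower}
k\sum_{e\ {\rm inner}}m(e)\,|\partial_ez_{i(e)}|\ \ge\ \sum_{f\ {\rm marked}}\pm\bigl(z_{i(f)-1}(v_f)-\tfrac23\bigr),
\end{equation}
with the plus sign for label 0 and the minus sign for label 1.

Add $k$ times the second sum in~\eqref{eq:cost} to both sides of~\eqref{eq:lower}. The left-hand side becomes $k\cost_h(z)$. By Lemma~\ref{lm:rank}(a), on the right we add $|z_{i(f)-1}(v_f)-1|$ for each marked edge $f$ such that $v_f$ is a side vertex. Consider the resulting contribution of the $i$th side.
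\begin{itemize}
\item The constants $-\frac23$ give $-\frac23(n_0-n_1)=2\delta-\frac23k$.
\item The edges with $v_f=b_i^0$ give nothing more, since $z_{i-1}(b_i^0)=0$.
\item Edges with $v_f=b_i^n$ occur only when $\delta=0$, by Lemma~\ref{lm:rank}(b). Then they have label 0, and each gives $z_{i-1}(b_i^n)=2\ge0$.
\item There are $k(\sigma^i_1-\sigma^i_n)$ remaining edges, and at most $\delta$ of them have label 1. Since $\pm s+|s-1|\ge\pm1$ for all real $s$, they give at least $k(\sigma^i_1-\sigma^i_n)-2\delta$.
\end{itemize}
So the $i$th side contributes at least $k(\sigma^i_1-\sigma^i_n)-\frac23k$. Summing over the three sides, we get $k\cost_h(z)\ge kW(\sigma)-2k$. This is~\eqref{eq:feas}.
\end{proof}

By Lemma~\ref{lm:suff} and (A), every feasible triple lies in $\Pscr_n$. By Lemma~\ref{lm:limit} and the reduction to rational points, every point of $\Pscr_n$ is feasible. In view of Statement~\ref{st:dual}, Theorem~\ref{tm:main} is proved.

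\section{Concluding Remarks} \label{sec:concl}

{\em First}, the theorem has a dual form. Let $z$ be any anchored map and $z'$ any monotone map of size 2 such that $\partial_ez_{i(e)}\ge|\partial_ez'_{i(e)}|$ on all inner edges. By Statement~\ref{st:green} and~\eqref{eq:feas}, every $\sigma\in\Pscr_n$ satisfies
$$
\sigma[z]+\sum_i\sum_{0<j<n}\gamma(b_i^j)\,|z'_{i-1}(b_i^j)-1|\ \ge\ W(\sigma)-2 .
$$
Conversely, the proof of Lemma~\ref{lm:suff} shows that on $\Ascr_n^3$ these inequalities imply all inequalities~\eqref{eq:horn} of positive degree. The pairs $(z,z')$ can be viewed as fractional two-step puzzles, and they yield nothing beyond the integral ones. For ordinary puzzles this is the content of~\cite{Ka}. It would be interesting to prove it here by uncrossing, without appeal to (B).

\smallskip
{\em Second}, Theorem~\ref{tm:main} concerns solvability only. In Corollary~\ref{cor:level} both $h$ and $g$ are real-valued. We do not claim that they can be chosen integral, or that the integer solutions count the fusion coefficient. Also, the algorithms of Corollary~\ref{cor:size} rest on general linear programming, and we have no combinatorial algorithm for a maximum triflow.

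\smallskip
{\em Third}, the symplectic case does not follow by restricting the system to self-dual spectra. In the group $Sp(2)$ of unitary $2\times2$ quaternionic matrices, three conjugates of ${\rm diag}(-1,1)$ never have product $I$. Indeed, three involutions with product $I$ commute, and the product of two commuting elements of this class is $\pm I$. In $SU(4)$, however, the matrices ${\rm diag}(1,1,-1,-1)$, ${\rm diag}(1,-1,1,-1)$ and ${\rm diag}(1,-1,-1,1)$ lie in the corresponding class and have product $I$. We leave open whether the symplectic and spin groups admit linear systems of polynomial size.

\end{document}
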